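\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Marked area rigidity in dimension three]{Asymptotic Plateau problems, Na\"im kernels, and marked area rigidity in dimension three}
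\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The marked area spectrum of a Riemannian metric on a closed hyperbolic $3$-manifold records the least area of each quasi-Fuchsian surface subgroup. We prove that it determines the metric, up to isotopy, among \emph{area simple} metrics: those for which the round circles at infinity span a continuous family of strictly stable minimal discs. This class is open and contains the hyperbolic metric. Neither of the two metrics being compared has to be hyperbolic, and they need not be close, conformal, analytic or generic. We first show that alternating sums of four areas recover the Na\"im kernel of the Jacobi operator of every nearly Fuchsian minimal surface. We then solve an inverse problem on closed surfaces: the Na\"im kernel of a positive Schr\"odinger operator determines the conformal structure and the potential.
\end{abstract}

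\maketitle

\section{Introduction}

\subsection{Background}
Burns and Katok \cite{BK85} asked whether a closed negatively curved manifold is determined by the lengths of its closed geodesics, marked by their free homotopy classes. Otal \cite{Ota90} and Croke \cite{Cro90} proved this for surfaces. In higher dimensions it holds when one of the two metrics is locally symmetric \cite{BCG95,Ham99}, and when the two metrics are close \cite{GL19}. This paper treats the version of the question in which closed geodesics are replaced by closed minimal surfaces.

\subsubsection{Marked area rigidity}
Let $M=\Gamma\backslash\HH^3$ be a closed oriented hyperbolic $3$-manifold. By the theorem of Kahn and Markovic \cite{KM12}, $\Gamma$ contains many quasi-Fuchsian closed surface groups. Each has a least area for any metric on $M$, and one asks: \emph{do these areas determine the metric?} Starting with Calegari, Marques and Neves \cite{CMN22}, rigidity theorems have been obtained when one metric is hyperbolic and the other satisfies a curvature inequality; see also \cite{LN21,ALS25}.

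Alvarez, Lefeuvre, Lowe and Smith \cite{ALLS26} took up the comparison of two metrics of variable curvature on the three-ball. They introduced area simple metrics and proved that a generic one is locally rigid within its conformal class. They left non-conformal pairs and closed manifolds as open directions.

\subsubsection{Content of the paper}
We solve the problem on closed manifolds for all pairs of area simple metrics. Two ingredients are of independent interest: an extension theorem for nearly geodesic surfaces, and a Calder\'on-type theorem whose data live on the circle at infinity of a closed surface.

\subsection{Main rigidity results}
All metrics are smooth and are lifted to $\HH^3$ when convenient. The hyperbolic metric is denoted by $g_0$.

\subsubsection{The marked area spectrum}
For a quasi-Fuchsian subgroup $\Pi<\Gamma$ isomorphic to the fundamental group of a closed orientable surface $\Sigma$, put
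\[
\cA_g(\Pi):=\inf\{\operatorname{Area}_g(f)\ :\ f:\Sigma\to M\text{ induces an isomorphism onto }\Pi\}.
\]
We call $\Pi$ \emph{$\eps$-Fuchsian} if it is the group of a closed immersed surface whose principal curvatures for $g_0$ are at most $\eps$ in absolute value.

\subsubsection{Area simple metrics}
The Jacobi operator of a minimal surface with unit normal $n$ and shape operator $A$ is $J=-\Delta+V$, where $V=-\operatorname{Ric}(n,n)-|A|^2$. The following definition adapts that of \cite{ALLS26} to closed manifolds.

\begin{defi}[Area simple metrics]\label{def:simple}
A metric $g$ on $M$ is \emph{area simple} if there are a constant $C$ and properly embedded $g$-minimal discs $D_g(c)\subset\HH^3$, one for each round circle $c\subset\partial\HH^3$, such that:
\begin{enumerate}[label=(\roman*)]
\item $D_g(c)$ is at Hausdorff distance at most $C$ from the totally geodesic plane spanned by $c$;
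\item $c\mapsto D_g(c)$ is $\Gamma$-equivariant, and continuous for smooth multiplicity-one convergence on compact sets;
\item $D_g(c)$ is strictly stable: it carries a function $h$ with $1\le h\le C$ and $Jh\ge1$.
\end{enumerate}
\end{defi}

The discs are then unique (Proposition \ref{prop:plateau}). The metric $g_0$ is area simple, and area simplicity is open in the $C^3$ topology (Corollary \ref{cor:open}). Such families go back to Gromov \cite{Gro91}. Lowe \cite{Low21} continues them along paths of negatively curved metrics for as long as $V$ stays positive, which is the case of constant $h$.

\subsubsection{Global rigidity}

\begin{theorem}[Marked area rigidity]\label{thm:main}
Let $g_1,g_2$ be area simple metrics on $M$, and let $\eps>0$. Suppose that
\[
\cA_{g_1}(\Pi)=\cA_{g_2}(\Pi)\qquad\text{for every $\eps$-Fuchsian subgroup }\Pi<\Gamma.
\]
Then $g_1=\Phi^*g_2$ for a diffeomorphism $\Phi$ of $M$ isotopic to the identity.
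\end{theorem}

In particular, the marked area spectrum separates all isotopy classes of metrics in a $C^3$ neighbourhood of $g_0$.

\subsection{Closing up nearly geodesic surfaces}
Call \emph{$\eps$-surface} a $C^{1,1}$ immersed surface whose principal curvatures for $g_0$ are at most $\eps$ in absolute value. An \emph{$\eps$-plane} is a complete, simply connected, co-oriented $\eps$-surface in $\HH^3$. The next statement plays the part of the closing lemma for geodesics.

\begin{theorem}[Extension]\label{thm:extension}
For every $\eps'>0$ there is $\eps>0$ with the following property. For every $\eps$-plane $P$, every $o\in P$ and every $R>0$, some closed orientable $\eps'$-surface in $M$ has a lift that coincides with $P$ in the ball $B(o,R)$.
\end{theorem}

\subsection{An inverse problem at infinity}
Let $J=-\Delta+V$ have positive first eigenvalue on a closed oriented Riemannian surface of genus at least two, with fundamental group $\Pi$. Let $G$ be the Green function of $J$ on the universal cover, and let $o$ be a base point. The \emph{Na\"im kernel} is
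\begin{equation}\label{eq:naim}
\Theta(\xi,\eta):=\lim_{y\to\eta}\lim_{x\to\xi}\frac{G(x,y)}{G(x,o)G(o,y)},\qquad\xi\ne\eta\in\partial\Pi .
\end{equation}
It is the analogue of the off-diagonal kernel of a Dirichlet-to-Neumann map. Moving $o$ multiplies it by a factor of the form $\kappa(\xi)\kappa(\eta)$.

\begin{theorem}[The Na\"im kernel determines the operator]\label{thm:naim}
Let $J_i=-\Delta_i+V_i$, $i=1,2$, be two such operators on surfaces with the same group $\Pi$. Suppose that $\Theta_1(\xi,\eta)=\kappa(\xi)\kappa(\eta)\Theta_2(\xi,\eta)$ for some positive function $\kappa$. Then there is a $\Pi$-equivariant conformal diffeomorphism $\phi$ between the universal covers such that $\phi^*(V_2\,dA_2)=V_1\,dA_1$.
\end{theorem}

\subsection{Strategy of proof}

\subsubsection{Step 1. From areas to the Na\"im kernel}
We push the boundary of a nearly geodesic plane upwards near a point $\xi$, near a point $\eta$, or near both. This gives four minimal discs. The alternating sum of their areas is finite, and Theorem \ref{thm:extension}, in a version for four planes, shows that the spectrum determines it. To leading order it equals $ab\,\Theta(\xi,\eta)$, where $a$ and $b$ are the displacements that the two bumps produce at the base point.

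\subsubsection{Step 2. From the Na\"im kernel to the Jacobi operator}
The potential does not decay at infinity and the boundary is only H\"older, so we do not work near the boundary. Instead, $\Theta$ determines the trace of a transfer operator for each $\gamma\in\Pi$. These traces control the Green function twisted by a character of $\Pi$. Letting the character tend to infinity reveals the conformal structure and then the potential.

\subsubsection{Step 3. From Jacobi operators to the metric}
We now have a conformal map between corresponding minimal discs of the two metrics. Its variation under a bump is governed by a holomorphic section of the square of the tangent bundle, which must vanish. It follows that these maps are isometries and that they fit together.

\subsection{Comparison with earlier works}

\subsubsection{Closed manifolds}
The results of \cite{CMN22,LN21} use equidistribution of nearly geodesic surfaces to reduce to an average, which a curvature inequality compares with its hyperbolic value. The same is true of \cite{ALS25}, which concerns surfaces of constant extrinsic curvature. Theorem \ref{thm:main} does not contain these results, since their metrics need not be area simple. Its novelty is that both metrics have variable curvature, so that no extremal model is available. Our alternating sum is modelled on Otal's use of cross-ratios \cite{Ota90}. The construction of closed surfaces rests on \cite{KM12,LM15}, from which we also take the devices of doubling and regluing along a cuff.

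\subsubsection{Manifolds with boundary}
Alexakis, Balehowsky and Nachman \cite{ABN20} observed that the second variation of least area gives the Dirichlet-to-Neumann map of the Jacobi operator. C\^arstea, Liimatainen and Tzou \cite{CLT24} recover individual minimal surfaces from higher variations, and with Lassas \cite{CLLT26} they recover a foliated ambient manifold. We follow this general scheme, with a countable set of data and no boundary. Unlike in \cite{ALLS26}, the surfaces that we use do not form a three-parameter family.

\subsubsection{Schr\"odinger operators}
The oscillating Cauchy operators of \S\ref{ss:large} come from Bukhgeim \cite{Buk08} and Guillarmou--Tzou \cite{GT11}. Torelli's theorem was applied to twisted Laplacians in \cite{CPS25}. Our traces are relatives of the Brownian loop masses studied in \cite{WX24}. Lemma \ref{lem:planar} is a nodal argument of Rad\'o type, in the spirit of \cite[\S5.1]{ALLS26}.

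\subsection{Perspectives}
Some hypothesis on the metrics is natural, since enlarging a metric on an open set that no least-area surface meets does not change the spectrum. We do not prove that area simplicity of one of the two metrics suffices, and we obtain no stability estimate. The two conjectures of \cite{ALLS26} about round circles on the ball are not addressed here.

\subsection{Organization of the paper}
\begin{itemize}
\item In \S\ref{s:prelim} we collect potential theory and solve the asymptotic Plateau problem for $\eps$-planes.
\item In \S\ref{s:closed} we prove Theorem \ref{thm:extension} and its version for four planes.
\item In \S\ref{s:bumps} we carry out the asymptotic analysis of bumps.
\item In \S\ref{s:inverse} we prove Theorem \ref{thm:naim}.
\item In \S\ref{s:rigidity} we prove Theorem \ref{thm:main}.
\end{itemize}

\section{Geometric preliminaries}\label{s:prelim}

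The letters $C,c,\delta$ denote positive constants that do not depend on the plane under consideration. We write $a\asymp b$ when $a/b$ lies between two such constants. In \S\S\ref{s:prelim}--\ref{s:closed}, $o(1)$ tends to zero with $\eps$ unless stated otherwise.

\subsection{Nearly geodesic surfaces}\label{ss:flat}
The following facts are classical for small $\eps$ \cite{Eps84,Uhl83}. An $\eps$-plane $P$ is properly embedded, its normal lines foliate $\HH^3$, and a geodesic joining two of its points stays $O(\eps)$-close to it. Its ideal boundary $\partial P$ is a Jordan curve, which bounds two open discs $\Omega^\pm(P)$. Seen from $x\in P$, this curve is $O(\eps)$-close to the circle $c_x$ spanning the tangent plane at $x$. Pointed $\eps$-planes form a compact space modulo $\Gamma$, for $C^1$ convergence on compact sets. Closed $\eps$-surfaces are $\pi_1$-injective and quasi-Fuchsian.

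We shall often assemble a surface from pieces so that each ball of radius $10$ is mapped $o(1)$-close to an isometric totally geodesic embedding. Averaging the signed distances to the approximating planes with a partition of unity then produces an $o(1)$-surface. We call this \emph{smoothing}. It is a local operation, and it is only performed within bounded distance of the seams.

\subsection{Stable operators}
Let $D$ be a complete Riemannian disc of bounded geometry that is quasi-isometric to $\HH^2$. Let $J=-\Delta+V$, where $V$ and its derivatives are bounded. Assume that $1\le h\le C$ and $Jh\ge1$ for some function $h$. We take for $h$ a multiple of the bounded solution of $Jh=1$, so that its derivatives are bounded.

\subsubsection{The maximum principle}
If $\varrho$ is a smoothed distance to a set and $\delta$ is small, then
\begin{equation}\label{eq:weight}
J(he^{\delta\varrho})\ge c\,e^{\delta\varrho}.
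\end{equation}
Consequently the maximum principle holds for bounded functions on any open set $\Omega\subset D$, and every bounded $w$ satisfies
\begin{equation}\label{eq:max}
|w(x)|\le C\sup_\Omega|Jw|+Ce^{-\delta d(x,\partial\Omega)}\sup_{\partial\Omega}|w|.
\end{equation}
Both inequalities persist for operators whose coefficients are uniformly close to those of $J$. By \eqref{eq:weight} and Harnack's inequality, the Green function satisfies
\begin{equation}\label{eq:green}
\int G(x,y)e^{\delta d(x,y)}\,dy\le C,\qquad c\,e^{-Cd(x,y)}\le G(x,y)\le Ce^{-\delta d(x,y)}\quad\text{if }d(x,y)\ge1 .
\end{equation}
In pointwise estimates we tacitly replace $G$ by $\min(G,1)$.

\subsubsection{Martin kernels}

\begin{theorem}[Ancona \cite{Anc87}, {\cite[Chapter V]{Anc90}}]\label{thm:ancona}
One has $G(x,z)G(z,y)\le CG(x,y)$, and the reverse inequality holds up to a constant when $z$ is within bounded distance of a geodesic from $x$ to $y$. The Martin boundary is the circle $\partial D$. The limits
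\[
K_\xi:=\lim_{y\to\xi}G(\cdot,y)/G(o,y),\qquad\xi\in\partial D,
\]
are minimal positive solutions: a positive solution bounded by a multiple of $K_\xi$ is a multiple of $K_\xi$.
\end{theorem}

The constants depend only on the bounds listed above. It follows that $K_\xi$ is unbounded along a ray to $\xi$ and tends to zero at every other boundary point. It also follows that $K_\xi K_\eta$ is bounded for $\xi\neq\eta$, and that $K_\xi$ varies continuously when $(D,J,o,\xi)$ converges.

Our discs will be quasi-isometrically embedded in $\HH^3$. Consider a geodesic of $\HH^3$ that follows $D$ along a segment, and let $s$ be the arclength coordinate of the nearest-point projection onto it. For $t$ in that segment, let $x_t\in D$ be a point near the point of coordinate $t$. Geodesics of $D$ from $\{s\le t\}$ to $\{s\ge t+1\}$ pass near $x_t$. A \emph{cutoff at $t$} is a fixed smooth function $\psi$ of $s-t$, equal to $0$ on $\{s\le t+\frac13\}$ and to $1$ on $\{s\ge t+\frac23\}$.

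\begin{lemma}\label{lem:half}
Let $w$ be a bounded solution of $Jw=0$ on $\{s>t\}$, and let $\psi$ be a cutoff at $t$. Then $\psi w=G([J,\psi]w)$, and $|w|\le C\sup|w|\cdot G(x_t,\cdot)$ on $\{s>t+2\}$. There is a uniform $r$ such that, if $w\ge0$, then $w\ge c\,w(x_{t+r})G(x_t,\cdot)$ on $\{s>t+r\}$.
\end{lemma}

\begin{proof}
The identity follows from \eqref{eq:max}. The upper bound then follows from Theorem \ref{thm:ancona} and \eqref{eq:green}. Let $G'$ be the Green function of $\{s>t\}$, and put $y=x_{t+r}$. Apply the upper bound to $(G-G')(\cdot,y)$. On $\{s>t+r\}$ this gives
\[
(G-G')(\cdot,y)\le CG(x_t,y)G(x_t,\cdot)\le CG(x_t,y)^2G(\cdot,y).
\]
So $G'(\cdot,y)\ge\frac12G(\cdot,y)$ there when $r$ is large. Finally, $w\ge c\,w(y)G'(\cdot,y)$ by Harnack's inequality and the maximum principle.
\end{proof}

Define the \emph{Wronskian}
\[
\Wr(u,v):=\int\langle\nabla\psi,u\nabla v-v\nabla u\rangle=\int v\,[J,\psi]u .
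\]
Suppose that $\psi=0$ near $\xi$ and $\psi=1$ near $\eta$. Divide the identity $\psi K_\xi=G([J,\psi]K_\xi)$ by $G(o,\cdot)$ and go to $\eta$. With $\Theta$ defined by \eqref{eq:naim}, dominated convergence gives
\begin{equation}\label{eq:wr}
\Wr(K_\xi,K_\eta)=\Theta(\xi,\eta)>0 .
\end{equation}
The objects $G$, $K_\xi$, $\Wr$ and $\Theta$ depend only on the conformal structure and on the $2$-form $V\,dA$.

\subsubsection{A nodal lemma}
The \emph{trace} at $\eta\in\partial D$ of a function $w$ is the limit of $w/G(o,\cdot)$ at $\eta$. The trace of $G(\cdot,y)$ is $K_\eta(y)$.

\begin{lemma}\label{lem:planar}
Fix $k$. Let each $w_m$ be a real linear combination of at most $k$ functions $G(\cdot,y)$. Suppose that, on a ball containing none of the poles, $w_m$ converges uniformly to a function that is not identically zero. Then there are only finitely many $\eta$ at which the trace of $w_m$ tends to zero.
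\end{lemma}

\begin{proof}
Shrink the ball $B$ so that the limit has no zero on $\overline B$. Suppose that the traces tend to zero at $\eta_1,\dots,\eta_{2N}$, listed in cyclic order, with $N>(k+1)^2$. The $K_{\eta_j}$ are linearly independent, and by unique continuation they remain so on $B$. Choose $f\in C_c^\infty(B)$ with $\int fK_{\eta_j}=(-1)^j$.

For small $\lambda>0$ and large $m$, the function $w=w_m+\lambda Gf$ has no zero on $B$ and has sign $(-1)^j$ near $\eta_j$. It tends to zero at infinity. By the maximum principle, each component of $\{w\ne0\}$ contains $B$ or surrounds a pole, so there are at most $k+1$ components. Two of the pairs $(\eta_{2j-1},\eta_{2j})$ therefore lie in the same pair of components. This gives two disjoint paths in the disc with interlaced endpoints, which is impossible.
\end{proof}

\begin{corollary}\label{cor:jets}
The functions $K_\eta$ separate the points of $D$. Moreover, let $z$ be a conformal coordinate near $x\in D$. No nontrivial linear relation among $K_\eta$, $\partial_zK_\eta$, $\partial_{\bar z}K_\eta$, $\partial_z^2K_\eta$ and $\partial_{\bar z}^2K_\eta$ holds at $x$ for infinitely many $\eta$.
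\end{corollary}

\begin{proof}
For the first claim, apply Lemma \ref{lem:planar} to $G(\cdot,x)-G(\cdot,x')$. For the second, we may assume that the relation is real. Apply it to the second variable of $G$. The result is singular at $x$, hence nonzero, and it is a limit of finite differences with boundedly many terms. The traces of these finite differences tend to zero at every $\eta$ satisfying the relation.
\end{proof}

\subsection{The asymptotic Plateau problem}

\begin{prop}\label{prop:plateau}
Let $g$ be area simple and let $\eps$ be small. Every $\eps$-plane $P$ determines a properly embedded $g$-minimal disc $D(P)=D_g(P)$ with the following properties, all constants being uniform.
\begin{enumerate}[label=(\roman*)]
\item $D(P)$ is at bounded Hausdorff distance from $P$, is quasi-isometrically embedded, has bounded geometry and a uniform tubular neighbourhood, and is strictly stable.
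\item A properly immersed, possibly branched, minimal surface without boundary whose limit set avoids $\Omega^-(P)$ lies on the closed positive side of $D(P)$. The same holds with signs reversed. In particular $D(P)$ depends only on $\partial P$, equivariantly and continuously.
\item If $P$ and $P'$ coincide in $B(x,r)$, with $x\in P$ and $r\ge r_0$, then near $x$ the disc $D(P')$ is a normal graph over $D(P)$ of $C^k$ norm at most $C_ke^{-\delta r}$.
\item If $P$ covers a closed surface with group $\Pi$, then $\cA_g(\Pi)$ is the area of $\Pi\backslash D(P)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The space of pairs $(c,x)$ with $x\in D_g(c)$ is compact modulo $\Gamma$. So the discs $D_g(c)$ have uniformly bounded geometry and uniform tubular neighbourhoods. For the same reason, points at bounded ambient distance are at bounded intrinsic distance, and short loops bound discs of bounded diameter. Thus (i) holds for these discs. The bounded solution of $Jh=1$ is unique, hence continuous in $c$.

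For $x,x'\in P$ at bounded distance, $D_g(c_x)$ and $D_g(c_{x'})$ are $o(1)$-close near $x$. Average their signed distance functions with a partition of unity. The zero set is a surface that is an $o(1)$ graph over $D_g(c_x)$ on a large ball around each $x\in P$. It is therefore quasi-isometric to $P$ and simply connected, and its mean curvature is $o(1)$. Averaging the functions $h$ gives a bounded positive strict supersolution on it. By \eqref{eq:max} and Schauder estimates, its Jacobi operator is uniformly invertible on spaces of bounded H\"older functions. The implicit function theorem gives $D(P)$ as an $o(1)$ graph over this surface.

(ii) Let $S$ be such a surface, and let $c$ bound a closed round disc contained in $\Omega^-(P)$. Shrink $c$ to a point inside that disc. The corresponding minimal discs can meet $S$ only in a fixed compact set, and they eventually miss it. By the strong maximum principle there is no first contact. So $S$ misses the side of $D_g(c)$ that faces the round disc. Apply this to circles $o(1)$-close to each $c_x$. We find that the part $S^-$ of $S$ on the negative side of $D(P)$ lies within $o(1)$ of $D(P)$.

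Suppose that $S^-$ is nonempty, and let $\varrho$ be a smoothed distance to a point. The distance to $D(P)$, divided by $he^{\delta\varrho}$, attains a positive maximum $t$ on $S^-$. At that point $S$ touches the graph of $-the^{\delta\varrho}$ from the side of $D(P)$. The height there is $o(1)$, so by \eqref{eq:weight} the mean curvature vector of this graph points strictly towards $D(P)$. This contradicts the maximum principle. Uniqueness follows, and it implies equivariance and continuity.

(iii) Inside $B(x,r-C)$, both discs are locally $o(1)$-close to the same discs $D_g(c_y)$. So one is a small graph over the other. Its height solves a linear equation with coefficients close to those of $J$. Apply \eqref{eq:max} and interior estimates.

(iv) The infimum is attained by a branched minimal immersion \cite{SY79}. Its lift is proper with limit set $\partial P$, so it takes values in $D(P)$ by (ii). It is a homotopy equivalence onto $\Pi\backslash D(P)$, which is itself a competitor.
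\end{proof}

\begin{corollary}\label{cor:open}
Area simple metrics form a $C^3$-open set containing $g_0$.
\end{corollary}

\begin{proof}
For $g_0$, take the totally geodesic planes, on which $V=2$. If $g'$ is $C^3$-close to an area simple metric $g$, then $D_g(c)$ has small $g'$-mean curvature. The implicit function theorem gives a unique small $g'$-minimal graph over it. Uniqueness gives equivariance and continuity, and a multiple of $h$ gives stability.
\end{proof}

\section{Closing up nearly geodesic surfaces}\label{s:closed}

\subsection{Surfaces through a closed geodesic}
We use the terminology of \cite[\S2]{KM12}. A closed surface in $M$ with a pants decomposition is \emph{$(R,\eps)$-good} if each cuff has complex half-length within $\eps$ of $R/2$ and complex twist within $\eps/R$ of $1$. The \emph{feet} of a pair of pants are the unit normals to its cuffs that point along its seams. The next statement combines \cite[Theorem 2.1]{KM12} with the ubiquitous, evenly footed measure of \cite[Theorem 2.10]{LM15}, glued as in \cite[Theorem 2.9 and \S3]{LM15}.

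\begin{theorem}[Kahn--Markovic, Liu--Markovic]\label{thm:km}
For small $\eps$ and all $R\ge R_0(M,\eps)$, there is a closed $(R,O(\eps))$-good surface in $M$ with the following property. Every closed geodesic of complex length within $\eps$ of $R$ occurs as a cuff, and the feet along it are $\eps$-dense in its unit normal bundle. The group of the surface is $(1+o(1))$-quasiconformally conjugate to a Fuchsian group.
\end{theorem}

A minimal disc in $\HH^3$ spanning a $K$-quasicircle, with $K$ near $1$, has principal curvatures $O(\log K)$ \cite{Sep16}. So this group is the group of a closed $o(1)$-surface.

Call a unit normal field along a closed geodesic \emph{$\eps$-parallel} if, over one period, it stays within $\eps$ of a parallel field. Its existence forces the holonomy angle to be $O(\eps)$.

\begin{lemma}\label{lem:through}
Let $a$ be a closed geodesic of length at least $R_1(M,\eps)$, and let $\nu$ be an $\eps$-parallel field along $a$. There is a closed orientable $o(1)$-surface containing a simple closed curve that runs once along $a$, within $o(1)$, and has conormal within $o(1)$ of $\nu$.
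\end{lemma}

\begin{proof}
Let $R$ be the length of $a$. Apply Theorem \ref{thm:km} with $C\eps$ in place of $\eps$, and choose a foot along $a$ within $O(\eps)$ of $\nu$. Lift $a$ to the geodesic $(0,\infty)$ so that this foot points towards $1$. At every scale the limit set is $o(1)$-close to a line through $0$. We must show that this line is close to $\R$ over a whole period.

Cross the seam at the chosen foot. At the next cuff, move by the twist to the nearest foot on the other side, cross its seam, and continue in this way. Each seam has complex length $2e^{-R/4+O(\eps)}$ \cite[\S2]{KM12}. Thus the $k$-th cuff is the image of $(0,\infty)$ under $B_1\cdots B_k$, where
\[
B_j(z)=\frac{z+\lambda_je^{t_j}}{1+\lambda_je^{-t_j}z},\qquad\lambda_j=e^{-R/4+O(\eps)},\qquad t_j=\pm(j-1)+O(\eps)\quad(j\le R).
\]
The sign is the same for all $j$. After replacing $z$ by $1/z$ if necessary, it is positive.

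Let $k\le R/2$, and compute the limit point $z_k=B_1\cdots B_k(0)$, starting from $B_k(0)=\lambda_ke^{t_k}$. While $|z|\asymp e^{k-R/4}$, the map $B_j$ adds to $\log z$ the quantity
\[
\log(1+\lambda_je^{t_j}/z)-\log(1+\lambda_je^{-t_j}z).
\]
This quantity, and its derivatives with respect to $\log z$, $\log\lambda_j$ and $t_j$, are $O(e^{j-k}+e^{k-j-R/2})$. These bounds have a bounded sum over $j$. Comparing with the case of real parameters, the discrete Gronwall inequality gives
\[
\log|z_k|=k-R/4+O(1),\qquad\arg z_k=O(\eps).
\]
These points cover half a period. The second foot of the same pair of pants lies at complex distance $R/2+O(\eps)$ from the first, and it covers the other half.
\end{proof}

\begin{lemma}[Caps]\label{lem:cap}
Let $a$ and $\nu$ be as in Lemma \ref{lem:through}, and let $R>0$. There is a compact oriented $o(1)$-surface with two boundary components. They run once along $a$ in opposite directions, both have inward conormal within $o(1)$ of $\nu$, and they have disjoint embedded collars of width $R$.
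\end{lemma}

\begin{proof}
Let $N\approx1/\eps$, and let $\nu_k$ be $\nu$ rotated about $a$ by $k\pi/N$, for $0\le k\le N$. Apply Lemma \ref{lem:through} to each $\nu_k$. By subgroup separability \cite{Sco78}, we may pass to finite covers in which the curve lifts to a non-separating simple curve with an arbitrarily wide collar. Cut along these curves. The $k$-th piece has two boundary components, with inward conormals near $\nu_k$ and $-\nu_k$. Glue the second of them to the first boundary component of the next piece, and smooth. The two free boundary components have inward conormals near $\nu_0=\nu$ and $-\nu_N=\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:extension}}\label{ss:construction}
Take $R$ large and put $Q=P\cap B(o,R)$. Locally, $\partial Q$ is $O(\eps)$-close to a horocycle in a tangent plane of $P$. Divide it by points $x_1,\dots,x_N$ into arcs of length between $\frac12$ and $1$. Let $v_k$ be the outward conormal and $w_k$ the unit tangent of $\partial Q$ at $x_k$.

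The frame flow of $M$ is mixing. So, when $R$ is large, there is a geodesic arc $e_k$ in $M$ from $x_k$ to $x_k$, of length $R+O(1)$, whose parallel transport carries the frame $(v_k,w_k)$ to $(-v_k,w_k)$, with errors at most $\eps$ in directions and frames. This is the connection principle of \cite[\S4]{LM15}. Take two copies of $Q$ and join the two copies of $x_k$ by $e_k$.

The arcs $e_k,e_{k+1}$ and the two copies of $[x_k,x_{k+1}]$ form a closed curve $c_k$. Up to errors $O(\eps)$ at four places, $c_k$ follows a planar model. This model has two long geodesic sides, two horocyclic sides of length at most $1$, and four right angles turning to the same side. The model and its geodesic representative bound an annulus of bounded width, lying on the side away from $Q$. The number of errors is bounded and the model is a uniform quasi-geodesic. Hence $c_k$ and its geodesic representative $a_k$ bound an annulus that is locally $O(\eps)$-close to the model annulus. The outward conormal $\nu_k$ of this annulus along $a_k$ is $O(\eps)$-parallel.

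Attach these annuli. The result is an orientable surface with boundary curves $a_1,\dots,a_N$. Take two copies of it, with opposite orientations. For each $k$, attach the cap of Lemma \ref{lem:cap} for $(a_k,\nu_k)$, with collars of width $R$, to the two copies of $a_k$. Every ball of radius $10$ meets boundedly many pieces and is $o(1)$-close to a totally geodesic one. Smoothing gives a closed orientable $o(1)$-surface that contains four copies of $P\cap B(o,R-C)$. \qed

\subsection{Mixed areas}
A \emph{square} consists of four $\eps$-planes $P_{ij}$, $i,j\in\{0,1\}$, through a point $o$, and two half-spaces $H_L,H_R$, such that
\[
P_{0j}=P_{1j}\ \text{ outside }H_L,\qquad P_{i0}=P_{i1}\ \text{ outside }H_R .
\]
We require that, seen from $o$, the diameters of the half-spaces be less than a small fixed fraction of the distance between them. Let $\zeta_\rho$ be a fixed smooth function of $d(o,\cdot)-\rho$, equal to $1$ on $B(o,\rho)$ and supported in $B(o,\rho+1)$. Define
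\[
I_g(\rho):=\int_{D_g(P_{10})}\zeta_\rho+\int_{D_g(P_{01})}\zeta_\rho-\int_{D_g(P_{00})}\zeta_\rho-\int_{D_g(P_{11})}\zeta_\rho .
\]

\begin{prop}\label{prop:mixed}
Let $g_1,g_2$ satisfy the hypotheses of Theorem \ref{thm:main}. For every square of sufficiently flat planes, $I_{g_1}(\rho)-I_{g_2}(\rho)\to0$ as $\rho\to\infty$.
\end{prop}

\begin{proof}
Choose four radial curves from $o$ in the common part of the planes. They should cut each $P_{ij}$ into a left sector containing $P_{ij}\cap H_L$, a right sector containing $P_{ij}\cap H_R$, and two middle sectors. Run the construction of \S\ref{ss:construction} for each $P_{ij}$ with $R=\rho^2$, including among the $x_k$ the points where these curves meet $\partial Q$.

Each $e_k$ depends only on the frame at $x_k$, each cap depends only on $c_k$, and smoothing is local. So we may make choices that depend only on $i$ in the left sector, only on $j$ in the right sector, and on neither in the middle sectors. This gives closed surfaces $\Sigma_{ij}$ with groups $\Pi_{ij}$. They do not depend on the metric. Each contains four copies of $o$, which we call the centres.

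Let $\cL\subset\Sigma_{ij}$ be a fixed-size neighbourhood of the four copies of the left sector and of the annuli and caps attached to them. Define $\cR$ likewise. For large $\rho$:
\begin{enumerate}[label=(\alph*)]
\item $\Sigma_{ij}\setminus\cR$ does not depend on $j$, and $\Sigma_{ij}\setminus\cL$ does not depend on $i$;
\item the frontiers of $\cL$ and $\cR$ are covered by $O(R)$ unit balls;
\item a point within $\rho/2+1$ of both $\cL$ and $\cR$ is within $\rho$ of a centre.
\end{enumerate}
To see (b), note that the frontiers follow boundedly many radial curves and arcs $e_k$. To see (c), note that a path of length $O(\rho)$ cannot cross a collar of a cap. Far from the copies of $Q$, such a path meets the neighbourhood of at most one $e_k$. Near a copy of $Q$, the sets $\cL$ and $\cR$ are neighbourhoods of two sectors separated by a definite angle.

Fix $g\in\{g_1,g_2\}$, and let $S_{ij}$ be the closed minimal surface in $\Pi_{ij}\backslash\HH^3$ given by Proposition \ref{prop:plateau}. Let $\zeta$ be the sum of the four copies of $\zeta_\rho$. Cut $1-\zeta$ in two according to the sign of $d(\cdot,\cL)-d(\cdot,\cR)$, evaluated at the nearest point of $\Sigma_{ij}$. This gives uniformly Lipschitz functions with $1=\zeta+\psi_L+\psi_R$. By (a) and (c), $\psi_L$ does not depend on $j$ and is supported at distance at least $\rho/2$ from $\cR$. The symmetric statement holds for $\psi_R$.

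Away from a bounded neighbourhood of $\cR$, the surface $S_{i1}$ is a small graph over $S_{i0}$. Its height $w$ satisfies $J'w=0$, where $J'$ is a symmetric operator in divergence form with coefficients $C^1$-close to those of $J$. By Kato's inequality, $J'|w|\le0$. Let $\varrho$ be a smoothed distance to $\cR$. Test this inequality against $he^{\delta\varrho}$, cut off near the frontier of $\cR$. By \eqref{eq:weight} and (b), we get $\int e^{\delta\varrho}|w|\le CR$. Together with interior estimates, this yields
\[
\Big|\int_{S_{i1}}\psi_L-\int_{S_{i0}}\psi_L\Big|\le CRe^{-c\rho}.
\]
The same holds for $\psi_R$, with the roles of the indices exchanged. By Proposition \ref{prop:plateau}(iii),
\[
\int_{S_{ij}}\zeta=4\int_{D_g(P_{ij})}\zeta_\rho+O(e^{C\rho-cR}).
\]
Since $R=\rho^2$, we conclude that
\[
\cA_g(\Pi_{10})+\cA_g(\Pi_{01})-\cA_g(\Pi_{00})-\cA_g(\Pi_{11})-4I_g(\rho)\longrightarrow0 .
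\]
The four values of the spectrum are the same for $g_1$ and $g_2$.
\end{proof}

\section{The asymptotic analysis of bumps}\label{s:bumps}

From now on, $o(1)$ refers to a sequence. We say that a plane is \emph{flat} if it is an $\eps$-plane for a sufficiently small $\eps$. This threshold will be lowered finitely many times.

\subsection{Bumps}
Fix $o\in\HH^3$. For $p\ne o$, let $H(p)$ be the half-space not containing $o$ whose boundary is orthogonal to $[o,p]$ at $p$.

\begin{defi}
A \emph{sequence of bumps receding to $\xi$} consists of flat planes $P_n,P_n'$ and points $p_n$ at bounded distance from $P_n$, with $P_n\to P$ and $p_n\to\xi\in\partial P$, such that:
\begin{enumerate}[label=(\roman*)]
\item $P_n'=P_n$ outside $H(p_n)$;
\item $\partial P_n'$ avoids $\Omega^-(P_n)$;
\item some point of $P_n'$ at bounded distance from $p_n$ is at distance at least $1$ from $P_n$.
\end{enumerate}
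\end{defi}

Constants may now depend on the bounds in this definition.

Bumps exist on every sequence of flat planes, towards every $\xi$. Choose a geodesic $\sigma$ with endpoints on $\partial P_n$, at a large bounded depth inside $H(p_n)$. Rotate the half of $P_n$ beyond $\sigma$ about $\sigma$, through an angle that increases from $0$ to $\theta$ as the distance to $\sigma$ goes from $1$ to $2$. Here $\theta$ is a large fixed multiple of $\eps$. The result is a $C\theta$-plane. In coordinates where $\sigma=(0,\infty)$, the curve $\partial P_n$ is $O(\eps)$-close at every scale to a line through $0$. So the rotated arc is disjoint from it, and lies in $\Omega^+(P_n)$ for one choice of the direction of rotation. We call these \emph{test bumps}.

\subsection{The main estimate}
Let $g$ be area simple. Take two sequences of bumps on the same planes $P_{00}=P_n$, at points $p=p_n\to\xi$ and $q=q_n\to\eta\neq\xi$. Performing the first, the second, or both gives a square $P_{ij}$ for large $n$. Write $D_{ij}=D_g(P_{ij})$. Choose base points on $D_{00}$ that converge to a base point of $D=D_g(P)$.

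Let $u,v,f$ be the heights of $D_{10},D_{01},D_{11}$ over $D_{00}$, where these are small normal graphs. Let $a$ and $b$ be the values of $u$ and $v$ at the base point. Write $\cH(w)$ for the mean curvature of the normal graph of $w$, normalized so that $\cH'(0)=J$. Finally, let $W(\xi,\eta)$ be the unique bounded solution on $D$ of
\begin{equation}\label{eq:W}
JW=-\cH''(0)(K_\xi,K_\eta).
\end{equation}
The right-hand side is $O(K_\xi K_\eta)$, hence bounded. The function $W(\xi,\eta)$ is \emph{symmetric} in $\xi$ and $\eta$, and it depends continuously on $(P,\xi,\eta)$.

\begin{prop}\label{prop:bumps}
As $n\to\infty$:
\begin{enumerate}[label=(\roman*)]
\item $u/a\to K_\xi$ and $v/b\to K_\eta$, smoothly on compact sets;
\item $(f-u-v)/ab\to W(\xi,\eta)$, smoothly on compact sets;
\item $I:=\lim_{\rho\to\infty}I_g(\rho)$ exists for large $n$, and $I/ab\to\Theta(\xi,\eta)$.
\end{enumerate}
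\end{prop}

\begin{proof}
Let $s$ be the projection coordinate on the geodesic through $p$ and $q$, with $s(o)=0$, $s(p)=-T$ and $s(q)=T'$. The two bumps lie in $\{s\le-T+1\}$ and $\{s\ge T'-1\}$. We identify $p$ and $q$ with nearby points of the discs.

\smallskip
\emph{Step 1: the size of $u$.} By Proposition \ref{prop:plateau}, on $\{s\ge-T+r\}$, with $r$ large, the function $u$ is defined and satisfies $0\le u\le Ce^{-\delta r}$. For fixed $r$, moreover, $u(x_{-T+r})$ is bounded below. Indeed, recentre at $p$ and pass to a limit. The two limit discs are ordered, and they are distinct by condition (iii) in the definition of a bump. So they are disjoint.

Harnack's inequality and interior estimates give $|\nabla^ku|\le C_ku$. Hence $|Ju|\le Cu^2$, and
\[
J(u^2/h)=2\frac uh\,Ju-\frac{u^2}{h^2}\,Jh-2h\Big|\nabla\frac uh\Big|^2\le-c\,u^2 .
\]
So, for a large constant $\Lambda$, the function $u+\Lambda u^2/h$ is a subsolution and $u-\Lambda u^2/h$ is a supersolution. Multiply them by $1-Ce^{-\delta r}$ and $1+Ce^{-\delta r}$ respectively, so that they are ordered. Perron's method gives a solution $\bar u$ of $J\bar u=0$ on $\{s>-T+r\}$ with
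\begin{equation}\label{eq:linear}
|\bar u/u-1|\le Ce^{-\delta r}.
\end{equation}
By Lemma \ref{lem:half} there is therefore a fixed $r_1$ such that
\begin{equation}\label{eq:size}
u\asymp G(p,\cdot)\ \text{ on }\{s\ge-T+r_1\},\qquad v\asymp G(q,\cdot)\ \text{ on }\{s\le T'-r_1\}.
\end{equation}
By Theorem \ref{thm:ancona}, every limit of $u/a$ is a solution comparable to $K_\xi$ and equal to $1$ at the base point. This proves (i). On the slab $\Omega=\{-T+r_1\le s\le T'-r_1\}$ we also get
\begin{equation}\label{eq:product}
ab\asymp G(p,q),\qquad u(x)v(x)\asymp ab\,G(x_{s(x)},x)^2 .
\end{equation}
The same argument applies to the height $v'$ of $D_{11}$ over $D_{10}$, and to the height $u'$ of $D_{11}$ over $D_{01}$. They satisfy \eqref{eq:size} with the Green functions of $D_{10}$ and $D_{01}$ respectively.

\smallskip
\emph{Step 2: the second difference.} Put $z=f-u-v$ on $\Omega$. Since $\cH$ vanishes at $0$, $u$, $v$ and $f$, there is an operator $J'$ close to $J$ such that
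\[
J'z=-\cH(u+v)=-\cH''(0)(u,v)+O\big(uv(u+v)\big).
\]
By \eqref{eq:max} and \eqref{eq:product}, $\sup_\Omega|z|\le C(ab+\sup_{\partial\Omega}|z|)$.

On the left boundary of $\Omega$ we have $|z|\le v+Cv'$ and $v\le Cab$. Apply \eqref{eq:max} to $v'$ on the part of $D_{10}$ where $s\le-T+r_1+k$. On the boundary of that part, $v'\le C(v+|z|)$ and $v\le C_kab$. Thus, on the left boundary of $\Omega$,
\[
v'\le Ce^{-ck}\big(C_kab+\sup\nolimits_\Omega|z|\big).
\]
The right boundary is treated in the same way. Taking $k$ large and absorbing the last term gives
\begin{equation}\label{eq:z}
\sup\nolimits_\Omega|z|\le Cab .
\end{equation}
Every limit of $z/ab$ is therefore a bounded solution of \eqref{eq:W}. This proves (ii).

\smallskip
\emph{Step 3: the mixed area.} Put $\mu=\sqrt{ab}$. By \eqref{eq:product} and Harnack's inequality, there is $t$ with $u(x_t)\asymp v(x_t)\asymp\mu$. Since $\mu\to0$, both $t+T$ and $T'-t$ tend to infinity. By \eqref{eq:size}, \eqref{eq:z} and Theorem \ref{thm:ancona},
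\begin{equation}\label{eq:tails}
v,v'\le C\mu\,G(x_t,\cdot)\ \text{ on }\{s\le t+1\},\qquad u,u'\le C\mu\,G(x_t,\cdot)\ \text{ on }\{s\ge t\},
\end{equation}
each with the Green function of the disc on which it is defined.

Let $\psi$ be a cutoff at $t$ on $D_{00}$. Extend it to the four discs so that it is constant along the normals of $D_{00}$ in the transition region. Write $\zeta_\rho=(1-\psi)\zeta_\rho+\psi\zeta_\rho$. For the first summand, compare $D_{i1}$ with $D_{i0}$. For the second, compare $D_{1j}$ with $D_{0j}$. By \eqref{eq:tails} and \eqref{eq:green}, the heights involved are integrable. So the limit $I$ exists, and terms containing $\nabla\zeta_\rho$ disappear in it.

Let $S_\tau$ be the graph of $\tau w$ over a minimal surface $S_0$, and suppose that $S_1$ is also minimal. For a weight $\varphi$, put $E(\tau)=\int_{S_\tau}\varphi$. The trapezoid rule gives
\[
E(1)-E(0)=\tfrac12\big(E'(0)+E'(1)\big)+O\Big(\int(|w|+|\nabla w|)^3\Big).
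\]
At $\tau=0$ and $\tau=1$, minimality gives $E'=\int\langle X,n\rangle\,\partial_n\varphi$, where $X$ is the variation field. Take $\varphi=\psi$ or $\varphi=1-\psi$, and suppose that $S_0,S_1$ are the graphs of $f_0,f_1$ over $D_{00}$ in the transition region. On the graph of $f_i$ we have $\partial_n\varphi=-\langle\nabla f_i,\nabla\varphi\rangle$, up to quadratic terms. By \eqref{eq:tails},
\[
E(1)-E(0)=-\tfrac12\int(f_1-f_0)\langle\nabla(f_0+f_1),\nabla\varphi\rangle+O(\mu^3).
\]
Add the four contributions. By \eqref{eq:z} and \eqref{eq:tails}, replacing $f$ by $u+v$ costs $O(\mu^3)$. We obtain
\[
I=\int\langle\nabla\psi,u\nabla v-v\nabla u\rangle+O(\mu^3).
\]

\emph{Step 4: moving the cutoff.} Take $\bar u$ and $\bar v$ as in \eqref{eq:linear}, with $r\to\infty$ so slowly that both are defined near the slab between $\{s=t\}$ and $\{s=0\}$. By \eqref{eq:product} and interior estimates, replacing $u,v$ by $\bar u,\bar v$ changes the Wronskian at either place by $o(ab)$. The field $\bar u\nabla\bar v-\bar v\nabla\bar u$ is divergence-free and integrable on the slab, so its two fluxes agree. At $s=0$, the Wronskian divided by $ab$ tends to $\Wr(K_\xi,K_\eta)$, by (i), \eqref{eq:product} and \eqref{eq:green}. Now \eqref{eq:wr} proves (iii).
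\end{proof}

\subsection{The spectrum determines the Na\"im kernel}

\begin{corollary}\label{cor:naim}
Let $g_1,g_2$ satisfy the hypotheses of Theorem \ref{thm:main}. Let $P$ be a flat plane, and choose base points on $D_{g_1}(P)$ and $D_{g_2}(P)$. There is a positive function $\kappa$ on $\partial P$ such that
\[
\Theta_1(\xi,\eta)=\kappa(\xi)\kappa(\eta)\,\Theta_2(\xi,\eta).
\]
Moreover, for every sequence of bumps receding to $\xi\in\partial P$, the displacements $a_1,a_2$ at the base points satisfy $a_2/a_1\to\kappa(\xi)$.
\end{corollary}

\begin{proof}
Add test bumps receding to two other points $\eta$ and $\eta'$. By Propositions \ref{prop:mixed} and \ref{prop:bumps}, $(a_2/a_1)(b_2/b_1)$ tends to $F(\xi,\eta):=\Theta_1(\xi,\eta)/\Theta_2(\xi,\eta)$. The same holds for the other two pairs. Hence
\[
(a_2/a_1)^2\longrightarrow F(\xi,\eta)F(\xi,\eta')/F(\eta,\eta').
\]
The left side does not involve $\eta,\eta'$, and the right side does not involve the sequence. So $\kappa(\xi):=\lim a_2/a_1$ depends only on $\xi$, and $F(\xi,\eta)=\kappa(\xi)\kappa(\eta)$.
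\end{proof}

\section{The inverse problem on closed surfaces}\label{s:inverse}

In this section we prove Theorem \ref{thm:naim}. By conformal invariance we may assume that both metrics are hyperbolic. A multiple of the first eigenfunction serves as $h$. We orient both surfaces by the same cyclic order on $\partial\Pi$. Facts about Schatten classes and the regularized determinant $\det_2$ can be found in \cite{Sim05}.

Multiply the Martin kernels of $J_2$ by $\kappa$, so that $\Wr(K_\xi,K_\eta)$ is the same for both operators. For $\gamma\in\Pi$ we have $K_\xi\circ\gamma=c_i(\gamma,\xi)K_{\gamma^{-1}\xi}$. Invariance of the Wronskian shows that $c_i(\gamma,\xi)c_i(\gamma,\eta)$ does not depend on $i$. Using three points, we get $c_1=c_2$. Thus
\begin{equation}\label{eq:data}
\Wr(K_\xi\circ\gamma,K_\eta)\ \text{ is the same for $J_1$ and $J_2$.}
\end{equation}

\subsection{The flux of a closed geodesic}
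Fix $\gamma\ne1$. Let $s$ be the projection coordinate on its axis, so that $s\circ\gamma=s+\ell$. Let $\psi$ be a function of $s$ that increases from $0$ to $1$ in the interior of $N=\{0\le s\le\ell/2\}$. The vector field
\[
j_\gamma(x):=(\nabla_y-\nabla_x)G(\gamma x,y)\big|_{y=x}
\]
is divergence-free and invariant under the centralizer of $\gamma$. It is integrable on $N$ with an exponential weight, by Theorem \ref{thm:ancona} and \eqref{eq:green}. Its \emph{flux} is
\[
\tau(\gamma):=\int\langle\nabla\psi,j_\gamma\rangle .
\]

\begin{prop}\label{prop:flux}
The flux $\tau(\gamma)$ is the same for $J_1$ and $J_2$.
\end{prop}

\begin{proof}
Define an operator on $L^2(N)$ by
\[
\cT f:=[J,\psi]\big((Gf)\circ\gamma\big).
\]
Its kernel is smooth. Together with its derivatives, it is $O(G(o,x)G(o,y))$. Summing over pairs of unit balls shows that $\cT$ is trace class. Integrating the kernel over the diagonal, and integrating once by parts, gives $\tr\cT=\tau(\gamma)$. By Lidskii's theorem, it suffices to recover the nonzero eigenvalues of $\cT$ and their algebraic multiplicities.

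As in Lemma \ref{lem:half}, $G\cT f=\psi\cdot(Gf)\circ\gamma$. Hence $\cT^mf=[J,\psi]((Gf)\circ\gamma^m)$. For $\xi$ near the repelling point of $\gamma$ and $\eta$ near the attracting point, put
\[
f_\xi=[J,\psi]K_\xi,\qquad\lambda_\eta(f)=\int K_\eta f .
\]
Then $\lambda_\eta(f)$ is the trace of $Gf$ at $\eta$, and
\begin{equation}\label{eq:coeff}
\lambda_\eta(\cT^mf_\xi)=\Wr(K_\xi\circ\gamma^m,K_\eta).
\end{equation}
Fix $r>0$. Let $E$ be the finite-dimensional spectral subspace of $\cT$ for the eigenvalues of modulus at least $r$, and let $\mathsf E$ be the spectral projector onto it. The space $E$ is invariant under complex conjugation.

\smallskip
\emph{The functionals $\lambda_\eta$ separate $E$.} The functions $\cT\delta_y=[J,\psi]G(\gamma\,\cdot,y)$, $y\in N$, span a space whose closure contains the range of $\cT$. Choose $y_1,\dots,y_k$ such that the $\mathsf E\cT\delta_{y_j}$ form a basis of $E$. Let $f\in E$ be real. Let $f_m$ be the combination of the $\cT\delta_{y_j}$ with $\mathsf Ef_m=\cT^{-m}f$. The rest of the spectrum lies in a disc of radius less than $r$, so $\cT^mf_m\to f$.

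On $\{s>\ell/2\}$, the function $G\cT^mf_m$ is a combination of the $k$ functions $G(\cdot,\gamma^{-m-1}y_j)$. It converges there to $Gf$, and its traces converge to $\lambda_\eta(f)$. If all $\lambda_\eta(f)$ vanish, Lemma \ref{lem:planar} gives $Gf=0$ on $\{s>\ell/2\}$. Then $\cT f=0$, and so $f=0$.

\smallskip
\emph{The vectors $\mathsf Ef_\xi$ span $E$.} The transpose of $[J,\psi]$ is $B=[J,1-\psi]$, so $\cT^tf=(GBf)\circ\gamma^{-1}$. Let $\cT'$ be the operator defined like $\cT$ from $\gamma^{-1}$ and $1-\psi$. Then $B\cT^t=\cT'B$. Let $f$ lie in the spectral subspace of $\cT^t$ dual to $E$, and suppose that it annihilates every $f_\xi$. Then $Bf$ lies in the corresponding spectral subspace of $\cT'$, and $\int K_\xi Bf=0$ for all $\xi$. By the previous paragraph $Bf=0$. Hence $\cT^tf=0$ and $f=0$.

\smallskip
By \eqref{eq:data} and \eqref{eq:coeff}, the meromorphic function $z\mapsto\lambda_\eta((z-\cT)^{-1}f_\xi)$ is the same for both operators. Its residue at $z\neq0$ is a matrix indexed by $(\xi,\eta)$. By the two claims, the rank of this matrix is the algebraic multiplicity of $z$.
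\end{proof}

\subsection{Twisted Green functions}
Let $\Sigma$ be the closed surface. For a character $\chi:\Pi\to\C^*$ close to a unitary one, the series
\[
G_\chi(x,y)=\sum_{\gamma\in\Pi}\chi(\gamma)^{-1}G(\gamma x,y)
\]
converges by \eqref{eq:green}. It inverts $J$ on functions satisfying $u\circ\gamma=\chi(\gamma)u$. Write $\chi=\exp\oint\omega$, with $\omega$ a complex harmonic $1$-form. The operators $e^{-\int\omega}Je^{\int\omega}$ form a holomorphic Fredholm family on $\Sigma$. So $G_\chi$ continues holomorphically to the complement of a hypersurface in $H^1(\Sigma;\C)$. We call these characters \emph{regular}.

The difference $G_\chi-G$ is smooth near the diagonal. It defines a function and a divergence-free vector field on $\Sigma$:
\[
r_\chi(x):=(G_\chi-G)(x,x),\qquad j_\chi(x):=(\nabla_y-\nabla_x)(G_\chi-G)\big|_{y=x}.
\]
Group the terms of the series by conjugacy classes, and let $\gamma_0$ denote the primitive root of $\gamma$. For every closed $1$-form $\omega$, unfolding gives
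\[
\int_\Sigma\omega(j_\chi)=\sum_{[\gamma]\ne1}\chi(\gamma)^{-1}\int_{\langle\gamma_0\rangle\backslash\HH^2}\omega(j_\gamma)=\sum_{[\gamma]\neq1}\chi(\gamma)^{-1}\,\tau(\gamma)\oint_{\gamma_0}\omega .
\]
By Proposition \ref{prop:flux} and analytic continuation,
\begin{equation}\label{eq:current}
\int_\Sigma\omega(j_\chi)\ \text{ is the same for $J_1$ and $J_2$, whenever $\chi$ is regular for both.}
\end{equation}

\subsection{Large characters}\label{ss:large}
Let $\alpha$ be a holomorphic $1$-form on $\Sigma$ with simple zeros. Call a sequence $t_n\to\infty$ \emph{admissible} if $t_n\int\Im\alpha\to0$ modulo $2\pi$ along every path whose endpoints are zeros of $\alpha$. By Dirichlet's approximation theorem such sequences exist, even for finitely many forms on different surfaces at once. Fix a nontrivial character $\chi_0:\Pi\to\{\pm1\}$, and put
\[
\chi_n:=\chi_0\exp\Big(t_n\oint\Re\alpha\Big).
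\]
These characters are real, and therefore so is $G_{\chi_n}$.

\begin{prop}\label{prop:large}
If $t_n$ is admissible, then $\chi_n$ is regular for large $n$. For every real $U\in C^\infty(\Sigma)$ and every real harmonic $1$-form $\omega$:
\begin{enumerate}[label=(\roman*)]
\item $\det_2(1+UG_{\chi_n})\to1$;
\item $\displaystyle\int_\Sigma\omega(j_{\chi_n})=\frac{t_n}\pi\int_\Sigma\langle\omega,\Re\alpha\rangle+o(t_n)$;
\item $\displaystyle\int_\Sigma Ur_{\chi_n}=-\frac1{2\pi}\int_\Sigma U\log(t_n|\alpha|)+c(U)+o(1)$, where $c(U)$ does not depend on $\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $t=t_n$. Let $F=\varphi+i\vartheta$ be a primitive of $\alpha$ that vanishes at one of its zeros. By admissibility, $t\vartheta=\vartheta_n+\epsilon_n$, where $e^{i\vartheta_n}$ is a function on $\Sigma$ and $\epsilon_n$ is harmonic and tends to zero locally uniformly. Moreover $e^{i\vartheta_n}\to1$ at every zero of $\alpha$. We write $\Delta=4\partial\bar\partial$, with the usual identification of functions and $2$-forms. On sections of the flat line bundle $L$ with holonomy $\chi_0$,
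\[
e^{-t\varphi}\,\partial\bar\partial\,e^{t\varphi}=e^{-i\vartheta_n}\,\partial_n\,e^{2i\vartheta_n}\,\bar\partial_n\,e^{-i\vartheta_n},\qquad\partial_n=e^{-i\epsilon_n}\partial e^{i\epsilon_n},\quad\bar\partial_n=e^{i\epsilon_n}\bar\partial e^{-i\epsilon_n}.
\]

\emph{Step 1: the inverse for $V=0$.} Since $L$ is unitary and nontrivial, $\bar\partial$ is injective on its sections, and $\partial$ maps $L$-valued $(0,1)$-forms onto $2$-forms. The kernel of the second operator is the orthogonal complement of the range of the first. It is the space $\mathsf H$ of antiholomorphic $L$-valued $1$-forms.

For large $n$, let $\mathsf P$ be the orthogonal projector onto the complement of the range of $\bar\partial_n$. Let $\cC$ be the left inverse of $\bar\partial_n$ that vanishes on this complement, and let $\cC'$ be the right inverse of $\partial_n$ with range orthogonal to $\ker\partial_n$. These operators converge as $n\to\infty$, in every Schatten class $S_p$ with $p>2$. Up to the gauge factors $e^{\pm i\epsilon_n}$, the kernels of $\cC$ and $\cC'$ are $1/\pi(x-y)$ and $1/\pi(\bar x-\bar y)$, plus convergent smooth terms.

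Put $\mathsf e=e^{-2i\vartheta_n}$ and $\mathsf M=\mathsf P\mathsf e|_{\ker\partial_n}$. The critical points of $\vartheta$ are the zeros of $\alpha$, and they have signature zero. By stationary phase, $t\mathsf M$ converges to the Hermitian form on $\mathsf H$ given by
\[
\sum_{\alpha(p)=0}c_p\,|\beta(p)|^2,\qquad c_p>0 .
\]
This form is definite. Indeed, if $\beta$ vanishes at every zero of $\alpha$, then $\beta/\bar\alpha$ is an antiholomorphic section of $L$, hence zero. So $\|\mathsf M^{-1}\|=O(t)$. The equation $\partial_n(e^{2i\vartheta_n}\bar\partial_nw)=f$ therefore has a unique solution, given by
\begin{equation}\label{eq:inverse}
\bar\partial_nw=\mathsf e\,(\cC'-\mathsf M^{-1}\mathsf P\mathsf e\,\cC')f,\qquad w=(\cC\,\mathsf e\,\cC'-\cC\,\mathsf e\,\mathsf M^{-1}\mathsf P\mathsf e\,\cC')f .
\end{equation}

For $\beta$ in a bounded set of smooth forms, we claim that $\|\cC(\mathsf e\beta)\|_{L^2}=O(t^{-3/4})$. Recall that $\cC$ maps $L^{4/3}$ to $L^2$. Cut $\beta$ at distance $t^{-1/2}$ from the zeros of $\alpha$. The inner part has $L^{4/3}$ norm $O(t^{-3/4})$. The outer part of $\mathsf e\beta$ equals $\bar\partial_n(\mathsf eb)-\mathsf e\,\bar\partial_nb$, where $b$ is the outer part of $\beta$ divided by $-2i\bar\partial\vartheta_n$. Both $\|b\|_{L^2}$ and $\|\bar\partial_nb\|_{L^{4/3}}$ are $O(t^{-3/4})$. This proves the claim. By transposition, $\|\mathsf P\mathsf e\,\cC'\|=O(t^{-3/4})$.

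The finite-rank terms in \eqref{eq:inverse} thus have trace norms $O(t^{1/4})$ and $O(t^{-1/2})$ respectively. Since $\mathsf e\to0$ weakly, $\cC\,\mathsf e\,\cC'\to0$ in $S_q$ for every $q>1$. So the inverse $\mathsf G_0$ of $e^{-t\varphi}(-\Delta)e^{t\varphi}$ tends to zero in $S_q$ for every $q>1$.

\smallskip
\emph{Step 2: adding the potential.} By a Neumann series, $\mathsf G=e^{-t\varphi}G_{\chi_n}e^{t\varphi}$ exists and tends to zero in $S_q$. This proves regularity and (i). The difference $\mathsf G-\mathsf G_0=-\mathsf G_0V\mathsf G$ has a $C^1$ kernel, and its trace norm tends to zero. After applying $e^{-t\varphi}\bar\partial e^{t\varphi}$, its trace norm is $O(t^{1/4})$, by \eqref{eq:inverse} and H\"older's inequality for $S_4$ and $S_{4/3}$. So this difference does not affect (ii) or (iii). Neither do the finite-rank terms.

\smallskip
\emph{Step 3: proof of (ii).} Put $R=G_{\chi_n}-G$. Then $j_{\chi_n}=\nabla r_{\chi_n}-2\nabla_xR|_{y=x}$, and the first term pairs to zero with $\omega$. By \eqref{eq:inverse}, up to the terms just discarded,
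\[
\bar\partial_xG_{\chi_n}(x,y)=-\frac14\,e^{t(\bar F(x)-\bar F(y))}\Big(\frac1{\pi(\bar x-\bar y)}+\text{smooth}\Big)d\bar x,
\]
where the smooth term is bounded uniformly in $n$. Hence $\bar\partial_xR|_{y=x}=-t\bar\alpha/4\pi+o(t)$ in the weak sense. As $R$ is real, $d_xR|_{y=x}=-t\Re\alpha/2\pi+o(t)$. This gives (ii).

\smallskip
\emph{Step 4: proof of (iii).} We must find the finite part on the diagonal of the kernel of $-\frac14\mathsf e^{-1}\cC\,\mathsf e\,\cC'$. By a partition of unity, assume that $U$ is supported in a small chart in which $F$ equals $z$ or $z^2$, up to a constant. Let $\beta$ be a radial cutoff near $0$.

Replace the kernels of $\cC$ and $\cC'$ by Cauchy kernels, cut off by $\beta$, and replace $\vartheta_n$ by $t\vartheta$. On the diagonal, the error is an oscillatory integral over $\Sigma\times\Sigma$ whose amplitude converges in $L^1$. It tends to zero by the Riemann--Lebesgue lemma. With the phase removed, the main term would be $-\frac1{2\pi}\log|x-y|+c_\beta+o(1)$ as $y\to x$. So the finite part is
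\[
c_\beta+\frac1{4\pi^2}\int_\C\frac{\beta(w)}{|w|^2}\Big(e^{2it(\vartheta(x)-\vartheta(x+w))}-1\Big)\,dw .
\]
If $F=z$, the phase equals $-2t\Im(F'(x)w)$. If $F=z^2$, it has the extra term $-2t\Im w^2$. After integration against $U(x)$, dropping this term costs at most $Ct\int|\hat U(4t\bar w)|\,dw=O(1/t)$, where $\hat U$ is a suitably normalized Fourier transform. Finally, as $|\lambda|\to\infty$,
\[
c_\beta+\frac1{4\pi^2}\int_\C\frac{\beta(w)}{|w|^2}\big(e^{-2i\Im(\lambda w)}-1\big)\,dw=-\frac1{2\pi}\log|\lambda|+c_0+o(1),
\]
with $c_0$ universal, and the error is $O(1+\log^+|\lambda|^{-1})$ for all $\lambda$. Take $\lambda=tF'(x)$ and use dominated convergence. In invariant terms, the value on the diagonal of $G_{\chi_n}+\frac1{2\pi}\log d$ is $-\frac1{2\pi}\log(t|\alpha|)+c_0+o(1)$ in the weak sense. Subtracting the value of $G+\frac1{2\pi}\log d$, which does not depend on $\alpha$, gives (iii).
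\end{proof}

\subsection{The conformal structure}
Let $X_1,X_2$ be the two marked Riemann surfaces. For a dense set of classes in $H^1(\Sigma;\R)$, the holomorphic forms on $X_1$ and $X_2$ whose real parts represent the class both have simple zeros. Choose a sequence that is admissible for both. By \eqref{eq:current} and Proposition \ref{prop:large}(ii), the two Hodge inner products on $H^1(\Sigma;\R)$ agree.

The hypothesis of Theorem \ref{thm:naim} passes to every finite normal cover $\hat\Sigma$, with group $\hat\Pi$. So the identity of $H^1(\hat\Sigma;\mathbb Z)$ is an isomorphism of polarized Hodge structures. By Torelli's theorem \cite[Theorem 12.1]{Mil86}, it is induced up to sign by a biholomorphism $f:\hat X_1\to\hat X_2$. A conformal automorphism is determined by its action on homology, so $f$ commutes with the deck group. Thus $f$ descends to a biholomorphism $X_1\to X_2$, and the resulting outer automorphism of $\Pi$ preserves every conjugacy class of $\Pi/\hat\Pi$.

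There are only finitely many biholomorphisms $X_1\to X_2$. So one of them works for a cofinal sequence of covers. Surface groups are conjugacy separable \cite{Ste72}, so this biholomorphism preserves every conjugacy class of $\Pi$. Hence $X_1$ and $X_2$ have the same marked length spectrum, and they are the same point of Teichm\"uller space.

\subsection{The potential}
We may now assume that $J_1$ and $J_2$ act on the same hyperbolic surface. Put $U=V_2-V_1$. The operators $J_1+\sigma U$, $0\le\sigma\le1$, are positive. We mark their Green functions and fluxes with a superscript $\sigma$.

Differentiate the flux using $\partial_\sigma G^\sigma=-G^\sigma UG^\sigma$. Green's formula gives
\[
\Wr\big(G^\sigma(\gamma\,\cdot,z),G^\sigma(\cdot,z)\big)=\big(\psi(z)-\psi(\gamma^{-1}z)\big)\,G^\sigma(\gamma z,z).
\]
Therefore, if $\gamma=\gamma_0^m$ with $\gamma_0$ primitive,
\[
\partial_\sigma\tau^\sigma(\gamma)=-m\int_{\langle\gamma_0\rangle\backslash\HH^2}U(z)\,G^\sigma(\gamma z,z)\,dz .
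\]
By Proposition \ref{prop:flux}, the integral of this over $\sigma\in[0,1]$ vanishes. Summing over conjugacy classes, we get
\[
\int_0^1\!\!\int_\Sigma Ur^\sigma_\chi\,d\sigma=0
\]
for $\chi$ close to a unitary character. On the other hand,
\[
\partial_\sigma\log\det\nolimits_2(1+\sigma UG^0_\chi)=\tr U(G^\sigma_\chi-G^0_\chi)=\int_\Sigma U(r^\sigma_\chi-r^0_\chi)+\int_\Sigma U\,(G^\sigma-G^0)(x,x),
\]
and the last integral does not depend on $\chi$. It follows that
\[
\det\nolimits_2(1+UG^0_\chi)\,\exp\int_\Sigma Ur_\chi^0
\]
is a nonzero constant. By analytic continuation this holds for all $\chi$ that are regular for $J_1$.

Apply Proposition \ref{prop:large}(i) and (iii). We find that $\int U=0$, and that $\int U\log|\alpha|$ takes the same value for all $\alpha$ with simple zeros. By continuity it takes this value for all $\alpha\ne0$.

Let $\alpha_0,\alpha$ be linearly independent. Then $\int U\log|\alpha/\alpha_0-\lambda|=0$ for all $\lambda\in\C$. Applying the Laplacian in $\lambda$ shows that the push-forward of $U\,dA$ under $\alpha/\alpha_0$ vanishes. Complete $\alpha_0$ to a basis $\alpha_0,\dots,\alpha_k$. The push-forward of $U\,dA$ under $(\alpha_1/\alpha_0,\dots,\alpha_k/\alpha_0)$ then has zero Fourier transform. If $\Sigma$ is not hyperelliptic, this map is injective, and so $U=0$.

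In general, replace $\Sigma$ by an unramified cyclic cover of degree three. Such a cover is not hyperelliptic. Otherwise the deck transformation would fix a point of the quotient sphere. Having order three, it would then fix the one or two preimages of that point. This completes the proof of Theorem \ref{thm:naim}. \qed

\section{Geometric rigidity results}\label{s:rigidity}

Let $g_1,g_2$ satisfy the hypotheses of Theorem \ref{thm:main}, and write $D_i(P)=D_{g_i}(P)$.

\subsection{Conformal maps between the minimal discs}

\begin{lemma}\label{lem:phi}
For every flat plane $P$ there is a unique conformal diffeomorphism $\phi_P:D_1(P)\to D_2(P)$ that moves points a bounded distance and satisfies $\phi_P^*(V_2\,dA_2)=V_1\,dA_1$. The bound is uniform. The map $\phi_P$ depends only on $\partial P$, equivariantly, and continuously for smooth convergence on compact sets.
\end{lemma}

\begin{proof}
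If $P$ covers a closed surface, existence follows from Corollary \ref{cor:naim} and Theorem \ref{thm:naim}. The map preserves Green functions. By \eqref{eq:green} it is a uniform quasi-isometry. It induces the identity at infinity, so it moves points a uniformly bounded distance. The logarithmic singularity of $G$ makes the map and its inverse uniformly continuous. Being conformal, they then have uniformly bounded derivatives. Theorem \ref{thm:extension} and compactness now give existence for every flat plane.

Two such maps differ by an automorphism $\phi$ of $D_1(P)$ that preserves $G$ and fixes the boundary pointwise. So $K_\xi\circ\phi=c(\xi)K_\xi$. Invariance of the Wronskian gives $c(\xi)c(\eta)=1$ for $\xi\neq\eta$, whence $c=1$. By Corollary \ref{cor:jets}, $\phi$ is the identity. The remaining assertions follow from uniqueness.
\end{proof}

We identify $D_1(P)$ with $D_2(P)$ by $\phi_P$, and we use the same base point on both. The Martin and Na\"im kernels then agree, so $\kappa=1$ in Corollary \ref{cor:naim}. Thus, for every receding sequence of bumps, the heights for the two metrics satisfy
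\begin{equation}\label{eq:heights}
u_2/u_1\longrightarrow1\quad\text{smoothly on compact sets.}
\end{equation}

\subsection{The variation of the conformal maps}
Let $(P_n,P_n')$ be bumps receding to $\xi\in\partial P$. Parametrize $D_1(P_n')$ and $D_2(P_n')$ as normal graphs over $D_1(P_n)=D_2(P_n)$. Then $\phi_{P_n'}$ becomes a map $\Psi_n$, defined on a large part of this disc. By Lemma \ref{lem:phi}, $\Psi_n$ tends to the identity. Let $a$ be the value of $u_1$ at the base point, and let $W_1,W_2$ be the solutions of \eqref{eq:W} for the two metrics.

\begin{lemma}\label{lem:Y}
The quotient $(\Psi_n-\mathrm{id})/a$ converges smoothly on compact sets to a vector field $Y_\xi$, which satisfies
\begin{equation}\label{eq:Y}
Y_\xi K_\eta=W_1(\xi,\eta)-W_2(\xi,\eta)\qquad\text{for all }\eta\ne\xi .
\end{equation}
In a conformal coordinate, $\partial_{\bar z}Y_\xi^z=K_\xi\,(A_1-A_2)^z_{\bar z}$, where $A_i$ is the shape operator for $g_i$.
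\end{lemma}

\begin{proof}
Add test bumps receding to $\eta$. Let $v_i$ and $v_i'$ be the heights that they produce over $D_i(P_n)$ and $D_i(P_n')$. Let $b$ be the value of $v_1$ at the base point.

For fixed $n$, apply \eqref{eq:heights} to the constant sequences of planes $P_n$ and $P_n'$. This allows us to place the $n$-th test bump so far away that
\[
v_2=v_1+o(ab),\qquad v_2'\circ\Psi_n=v_1'+o(ab),
\]
smoothly on compact sets. In the notation of Proposition \ref{prop:bumps}, $v'=f-u+O(uv(u+v))$. So part (ii) of that proposition gives $v_i'=v_i+ab\,(W_i(\xi,\eta)+o(1))$. With $k_n=v_1/b$, we obtain
\[
k_n\circ\Psi_n-k_n=a\,\big(W_1(\xi,\eta)-W_2(\xi,\eta)+o(1)\big),\qquad k_n\to K_\eta .
\]
By Corollary \ref{cor:jets}, near any point there are two values of $\eta$ for which the $K_\eta$ form a coordinate system. This proves convergence and \eqref{eq:Y}.

The graph of $u_i$ has induced metric $g_i((1+2u_iA_i)\,\cdot,\cdot)+O(a^2)$, and $\Psi_n$ is conformal for these two metrics. Divide the resulting identity by $a$ and pass to the limit to get the last assertion.
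\end{proof}

\begin{prop}\label{prop:Yzero}
For every flat plane and every $\xi$, we have $Y_\xi=0$ and $A_1=A_2$.
\end{prop}

\begin{proof}
Suppose first that $P$ covers a closed surface $\Sigma$. The right side of \eqref{eq:Y} is symmetric, so
\[
Y_\xi K_\eta=Y_\eta K_\xi .
\]
Use this for two values of $\eta$ giving local coordinates. It shows that $Y_\xi=B(dK_\xi)$ for all other $\xi$, where $B$ is a smooth bundle map from $1$-forms to vector fields that does not depend on $\xi$. By Corollary \ref{cor:jets}, $B$ does not depend on the choices made. So it is globally defined, and the formula holds for every $\xi$. Changing the base point multiplies $Y_\xi$ and $K_\xi$ by the same constant. Hence $B$ descends to $\Sigma$.

Write $Y^z_\xi=\beta\,\partial_zK_\xi+\beta'\,\partial_{\bar z}K_\xi$ and substitute in the last assertion of Lemma \ref{lem:Y}. Since $\partial_z\partial_{\bar z}K_\xi$ is a multiple of $K_\xi$, we get a linear relation of the kind considered in Corollary \ref{cor:jets}. The coefficient of $\partial_{\bar z}^2K_\xi$ gives $\beta'=0$. The coefficient of $\partial_zK_\xi$ gives $\partial_{\bar z}\beta=0$. Thus $\beta\,\partial_z\otimes\partial_z$ is a holomorphic section of a line bundle of negative degree on $\Sigma$, and it vanishes. So $Y_\xi=0$, and $W_1=W_2$ by \eqref{eq:Y}.

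By Theorem \ref{thm:extension} and continuity, $W_1=W_2$ for every flat plane. Then \eqref{eq:Y} gives $Y_\xi=0$. The last assertion of Lemma \ref{lem:Y} gives $A_1=A_2$, since both operators are symmetric and trace-free.
\end{proof}

\begin{corollary}\label{cor:isometry}
For every flat plane, $\phi_P$ is an isometry.
\end{corollary}

\begin{proof}
Take test bumps $P_n'$ on $P$ receding to $\xi$. The shape operator of the graph of $u$ is
\[
A-(\operatorname{Hess}u)^\sharp+uS+O(a^2),
\]
where $S$ is a tensor that does not depend on $u$. Apply $A_1=A_2$ to $P$ and to $P_n'$, and use $\Psi_n=\mathrm{id}+o(a)$. In the limit,
\[
(\operatorname{Hess}_1K_\xi)^{\sharp_1}-(\operatorname{Hess}_2K_\xi)^{\sharp_2}=K_\xi\,(S_1-S_2).
\]
Write the two induced metrics as $e^{2\omega_i}|dz|^2$. In the trace-free part of this identity, the coefficient of $\partial_{\bar z}^2K_\xi$ is a nonzero multiple of $e^{-2\omega_1}-e^{-2\omega_2}$. It vanishes by Corollary \ref{cor:jets}.
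\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Use upper half-space coordinates $(x^1,x^2,x^3)$, with $x^3>0$. Let $c_t$ be the round circle $\{x^2=t\}\cup\{\infty\}$. By Proposition \ref{prop:plateau}(ii) and the strong maximum principle, the discs $D_i(c_t)$ are pairwise disjoint and ordered. They vary continuously and leave every compact set as $t\to\pm\infty$, so they cover $\HH^3$. Define a homeomorphism $\Phi$ of $\HH^3$ by
\[
\Phi=\phi_{c_t}\quad\text{on }D_1(c_t).
\]
It moves points a bounded distance.

\subsubsection{The map $\Phi$ is an isometry}
Fix $x\in D_1(c_t)$ and put $y=\Phi(x)$. Let $n_1$ and $n_2$ be the positive unit normals at $x$ and $y$. Let $x'\to x$, with $x'\in D_1(c_{t'})$. We treat the case $t'>t$. The case $t'<t$ is symmetric, and the case $t'=t$ is immediate.

Fix a small $\theta>0$ and put $r=(t'-t)/\theta$. Choose a smooth $\beta\ge0$, supported in $[-1,1]$, with $\sum_{j\in\mathbb Z}\beta(\cdot-j)=1$. Choose a smooth $\zeta$ with values in $[0,1]$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Enumerate the integers as $j_1,j_2,\dots$, and set
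\[
P_k:=\Big\{x^2=t+\theta r\,\zeta(x^3/r)\sum_{l\le k}\beta(x^1/r-j_l)\Big\}.
\]
These are $C\theta$-planes. The first has boundary $c_t$, and they converge to a plane with boundary $c_{t'}$. Each pair $(P_k,P_{k+1})$ is a bump at Euclidean scale $r$, with bounds depending only on $\theta$. As $r\to0$, these bumps recede uniformly in $k$. By compactness, \eqref{eq:heights} and Proposition \ref{prop:Yzero} therefore apply with errors that are uniform in $k$.

Put $x_0=x$. Let $x_{k+1}\in D_1(P_{k+1})$ be obtained from $x_k$ by moving a distance $u_k$ along the normal to $D_1(P_k)$. Put $y_k=\phi_{P_k}(x_k)$. As $r\to0$, all these discs converge smoothly to $D_i(c_t)$. In local coordinates, \eqref{eq:heights} and Proposition \ref{prop:Yzero} give
\[
x_{k+1}-x_k=u_k\,(n_1+o(1)),\qquad y_{k+1}-y_k=u_k\,(n_2+o(1)).
\]
The points $x_k$ cannot cross $D_1(c_{t'})$, so $u=\sum u_k$ is $o(1)$. Hence $x_k$ converges to a point $x_\infty\in D_1(c_{t'})$, and
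\[
x_\infty-x=u\,(n_1+o(1)),\qquad\Phi(x_\infty)-y=u\,(n_2+o(1)).
\]
The points $x'$ and $x_\infty$ lie on the same disc, and $\phi_{c_{t'}}$ converges to $\phi_{c_t}$ in $C^1$. It follows that $\Phi$ is differentiable at $x$. Its differential equals $d\phi_{c_t}$ on the tangent plane and sends $n_1$ to $n_2$. By Corollary \ref{cor:isometry} this differential is a linear isometry, and it depends continuously on $x$. So $\Phi:(\HH^3,g_1)\to(\HH^3,g_2)$ is an isometry, and in particular it is smooth.

\subsubsection{Equivariance}
For $\gamma\in\Gamma$, the map $\Phi^{-1}\gamma^{-1}\Phi\gamma$ is an isometry of $g_1$ that moves points a bounded distance. By Proposition \ref{prop:plateau}(ii) it preserves each $D_1(c_t)$. By the uniqueness in Lemma \ref{lem:phi}, it is the identity on each of them. So $\Phi$ commutes with $\Gamma$, and it descends to an isometry $(M,g_1)\to(M,g_2)$ homotopic to the identity. A diffeomorphism of a closed hyperbolic $3$-manifold that is homotopic to the identity is isotopic to it \cite{GMT03}. This proves Theorem \ref{thm:main}. \qed

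\end{document}
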